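# Complex Boundary Arm Exponents for the Random-Cluster Model with $q>4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the half-plane one-arm probability of the critical planar random-cluster model with $q>4$ below the correlation length, up to constants that are uniform as $q\downarrow4$. It is governed by the SLE boundary arm exponent $8/\kappa-1$ at two complex conjugate values of $\kappa$. We also prove the drift of the bulk magnetic exponent predicted by complex conformal field theory.

## 1 Introduction

For $1\le q\le4$, interfaces of the critical planar random-cluster model are described by $\mathrm{SLE}_\kappa$ with $\sqrt q=-2\cos(4\pi/\kappa)$. Wu and Zhan [WZ16] computed the boundary arm exponents of SLE in order to obtain the half-plane arm exponents of lattice models. The first of them is $\alpha_1^+=8/\kappa-1$. Proofs of the convergence needed for this program have recently appeared, in [ADHLM26] for $q=4$ and in [Ope26] for $1\le q\le 4$.

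For $q>4$, the transition is discontinuous [DGHMT21] and $\kappa$ is no longer real. However, the correlation length is of order $\exp(\pi^2/\sqrt{q-4})$, which leaves a very long range of scales. Gorbenko, Rychkov and Zan [GRZ18] predicted that on these scales the model is controlled by two complex conformal field theories, so that its apparent exponents drift slowly with the scale. They call this behavior *walking*. In this paper, we prove it for the boundary one-arm exponent and for the bulk magnetic exponent.

Fix $q\in(4,5]$ and set
$$\sqrt q=2\cosh\lambda,\qquad \theta=\frac{2\lambda}{\pi},\qquad \ell=e^{\pi/\theta},\qquad s(R)=\frac{\sin(\theta\log R)}{\theta}.$$
The scale $\ell$ is comparable to the correlation length. The solutions of $\sqrt q=-2\cos(4\pi/\kappa)$ near $\kappa=4$ give $8/\kappa-1\in\{\alpha,\bar\alpha\}$, where $\alpha=1-i\theta$.

We draw the square lattice as $\{(x,y)\in\mathbb Z^2:x+y\text{ even}\}$, with edges between diagonal neighbors. Let $\mathbb H$ be the part with $y\ge0$, and let $B_R=\mathbb H\cap([-R,R]\times[0,R])$. Let $\partial B_R$ be the set of its vertices with $|x|=R$ or $y=R$. The rest of the line $y=0$ is always free.

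The critical measure $\mathbb P_G$ on a graph $G$ gives a configuration $\omega$ the weight $q^{|\omega|/2+k(\omega)}$. Here $|\omega|$ counts open edges and $k(\omega)$ counts clusters after the boundary wiring. Superscripts $0$ and $1$ denote free and wired boundary conditions.

**Theorem 1.1.** *There is a universal $c_0>0$ such that, for any integer $2\le R\le c_0\ell$ and any boundary condition on $\partial B_{2R}$,*
$$\mathbb P_{B_{2R}}[0\leftrightarrow\partial B_R]\asymp\frac{\sin(\theta\log R)}{\theta R}=\frac{R^{-\alpha}-R^{-\bar\alpha}}{\bar\alpha-\alpha},\tag{1.1}$$
$$\mathbb P^0_{\mathbb H}[0\leftrightarrow(2R,0)]\asymp\left(\frac{\sin(\theta\log R)}{\theta R}\right)^2,\tag{1.2}$$
*where the constants in $\asymp$ are universal. In particular, they do not depend on $q$.*

Thus the apparent boundary exponent is $1-\theta\cot(\theta\log R)$, and the correlation length is the scale at which the sine returns to zero.

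On a cylinder, we obtain sharp asymptotics. For even $N$ and $M$, restrict $\mathbb H$ to $0\le y\le M$, identify $x$ with $x+N$, and leave both ends free. Let $k_\circ(\omega)$ be the number of clusters that wind around the cylinder. For $w\ge0$, consider the weight
$$q^{|\omega|/2+k(\omega)-k_\circ(\omega)}\,w^{2k_\circ(\omega)},$$
with partition function $Z_M(w)$ and probability measure $\mu^w_{N,M}$. The choice $w=\sqrt q$ gives the random-cluster measure. Define
$$p_N(w)=\lim_{M\to\infty}\mu^w_{N,M}[\text{the cluster of $0$ winds}],\qquad \Delta_N(w)=\frac N{2\pi}\lim_{M\to\infty}\frac1M\log\frac{Z_M(\sqrt q)}{Z_M(w)}.$$
The ratio $Z_M(0)/Z_M(\sqrt q)$ is the probability that a dual path joins the two ends. Hence $2\pi\Delta_N(0)/N$ is the inverse correlation length along the cylinder, and $\Delta_N(0)$ is the magnetic exponent seen at scale $N$.

In the next two theorems, $R_0$ is a large universal constant and $N$ is even with $R_0\le N\le\ell/R_0$.

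**Theorem 1.2.** *For $\varphi\in(0,\pi/2)$, we have*
$$N\,p_N(2\cos\varphi)=\frac{4\cot\varphi}{\pi^2}\Big(\varphi\, s(N)+O(\log s(N))\Big),$$
*where the constant in $O$ is universal.*

**Theorem 1.3.** *For $\varphi\in[0,\pi/2]$, we have*
$$\Delta_N(2\cos\varphi)=\frac{\varphi^2}{2\pi^2}\Big(1+\frac\theta2\cot(\theta\log N)\Big)+O\Big(\frac{\log s(N)}{s(N)^2}\Big),$$
*where the constant in $O$ is universal. In particular,*
$$\Delta_N(0)=\frac18+\frac\theta{16}\cot(\theta\log N)+O\Big(\frac{\log s(N)}{s(N)^2}\Big).$$

These are statements about the limit $q\downarrow4$. If $N=\ell^{\,t}$ with $t\in(0,1)$ fixed, then the drift in $\Delta_N(0)$ is $\frac{\theta}{16}\cot(\pi t)$, and the error is $O_t(\theta^2\log\frac1\theta)$. The same function $\theta\cot(\theta\log N)$ drives the boundary and the bulk exponent.

The exponents of [WZ16] satisfy $\alpha^+_{2j-1}=j^2+\frac{j(j+1)}2(\alpha_1^+-1)$. This suggests that the $(2j-1)$-arm probability has order $R^{-j^2}s(R)^{j(j+1)/2}$. We do not prove this for $j\ge2$.

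The proofs use no scaling limit. We express $p_N(w)$ exactly through the Bethe roots of a transfer matrix (Proposition 4.1). These roots lie on a circle and fill an arc whose length is proportional to $\log N$. The sine in (1.1) is a Fourier coefficient of this arc.

**Relation to previous results.** The renormalization flow near $q=4$ goes back to [CNS80]. Theorem 1.3 is the finite-volume form of the drifting dimensions of [GRZ18], and the same flow gives (1.1) heuristically. Numerical support can be found in [MH19, JW24]. Rigorous results for $q\downarrow4$ include the size of the correlation length [DGHMT21] and its asymptotic isotropy [MM26]. To our knowledge, the complex exponents had not been established rigorously.

We borrow several ideas from integrable systems:

- reading a transfer matrix as a boundary perturbation, and expanding it at infinite spectral parameter [BLZ96, FLS96];
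- the Wronskian relation [BLZ96, PS99];
- continuation of Bethe roots in the anisotropy [YY66, DGHMT21];
- the integral equation for the counting function, and the quadratic identity used in Section 5 [dVW85, KBP91, DdV92].

For $q=1$, an exact boundary passage probability on a strip was found in [IP12] by a different method.

## 2 Preliminaries

**Notations.** We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Constants are universal unless they carry a subscript indicating a dependence. We set $n=\sqrt q$ and $L=N/2$. We use the FKG inequality, the spatial Markov property, comparison between boundary conditions, finite energy and self-duality as in [Gri06].

### 2.1 Crossing estimates

**Lemma 2.1.** *Fix $\delta\in(0,1)$ and suppose $10/\delta\le R\le\ell$. Consider a rectangle with side lengths in $[\delta R,10R]$, with arbitrary boundary conditions at distance $\delta R$ from it. It is crossed in any prescribed direction by an open path with probability at least $c_\delta>0$. The same holds for dual paths.*

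*Proof.* We use the standard coordinates of $\mathbb Z^2$ and quote two results. First, by [DGHMT21], the exponential decay rate of $\mathbb P^0_{\mathbb Z^2}[0\text{ is connected to graph distance }r]$ is
$$\xi^{-1}=\lambda+2\sum_{k\ge1}\frac{(-1)^k}k\tanh(k\lambda)>0,$$
and $\xi^{-1}\sim8\exp(-\pi^2/\sqrt{q-4})$ as $q\downarrow4$. Thus $\xi\asymp\ell$.

Second, for $r\in9\mathbb N$, define
$$d_r=\limsup_{t\to\infty}\mathbb P^0_{[0,tr]\times[-r,2r]}\big[[0,tr]\times[0,r]\text{ is crossed horizontally}\big]^{1/t}.$$
The renormalization inequality of [DT20, Section 5.3] says that, at the critical point,
$$d_{3r}\le j^{C}\,d_r^{\,3-9/j}\qquad\text{for all integers }j\ge2.\tag{2.1}$$
It is stated there for a fixed $q$, and we use it with one constant $C$ for all $q\in[4,5]$. This is what the proof gives. It starts from crossing bounds under favorable boundary conditions, which here follow from self-duality. After that, $q$ enters only through bounded costs of rewiring boundary vertices and modifying edges.

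Set $v_k=-3^{-k}\log d_{3^kr}$. Applying (2.1) with $j=2^{k+3}$ at step $k$ gives $v_k\ge v_0/4-C'$ for all $k$. Hence, if $d_r$ is below a small universal constant, then $d_{r'}\le e^{-r'/r}$ for all $r'=3^kr$.

Suppose this happens. Let $D$ be a box containing $0$ and $(x,0)$, where $x>0$. Chaining translates by FKG gives $d_{r'}\ge\mathbb P^0_D[0\leftrightarrow(x,0)]^{r'/x}$ for large $r'$. Letting $D$ grow, we get $\mathbb P^0_{\mathbb Z^2}[0\leftrightarrow(x,0)]\le e^{-x/r}$. By reflection and FKG, this implies $\xi\lesssim r$. We conclude that $d_r\gtrsim1$ for all $r\le c_1\ell$, with $c_1$ universal.

Cut the strip into blocks of length $9r$, each made of three squares. Given all other edges, a square has a vertical dual crossing with probability $\gtrsim1$, by self-duality. Thus, at a constant cost per block, we may require that the middle part of each block is crossed by an open path and that both outer squares have vertical dual crossings. Conditioning on the outermost dual crossings in each block gives
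$$\mathbb P^0_{[0,9r]\times[-r,2r]}\big[[3r,6r]\times[0,r]\text{ is crossed horizontally}\big]\gtrsim d_r^9\gtrsim1.$$
Chaining a bounded number of such crossings, with $r$ a small multiple of $\delta R$, proves the claim for open paths. Bounded scales are covered by finite energy, and dual paths by self-duality. ∎

We record two consequences for $r\le\ell$. Given all other edges, a half-annulus $B_{2r}\setminus B_r$ has no open crossing with probability $\gtrsim1$. Indeed, its configuration is dominated by that of a wired full annulus. Conditioning on the cluster of $\partial B_{2r}$ then gives
$$\mathbb P^1_{B_{2r}}[V]\lesssim\mathbb P^0_{B_{2r}}[V]\quad\text{for increasing events $V$ depending on }B_r.\tag{2.2}$$

### 2.2 Loops and the transfer matrix

Each unit square of the cylinder contains one primal and one dual edge, exactly one of which is open. Draw two arcs in the square that join midpoints of its sides and avoid the open edge. The square is of type 1 if the arcs are W–N and S–E, and of type 2 otherwise. Close the arcs by a *cap* around each primal vertex on the two ends of the cylinder.

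By Euler's formula, $\mu^w_{N,M}$ gives weight $n$ to each contractible loop and weight $w$ to each winding loop. The cluster of $0$ winds if and only if the loop through the cap at $0$ winds.

A *pattern* is an isotopy class of non-crossing pairings of $N$ points, drawn in the half-infinite cylinder above them. Let $\beta$ be the pattern of caps and $\beta'$ its shift by one. Define
$$a=\sinh\lambda(\tfrac12-iz),\qquad b=\sinh\lambda(\tfrac12+iz),\qquad c=\sinh\lambda.$$
Then $a^2+b^2+nab=c^2$ and $ab=\frac12(\cosh\lambda-\cos2\lambda z)$.

The operator $T(z)$ adds a row of squares below a pattern. It gives weights $a$ and $b$ to the two types, and weights $n$ and $w$ to completed loops. We restrict it to the span of the patterns that can be obtained from $\beta$. Let $\langle\cdot\rangle$ be the linear form that closes a pattern from below by caps and weighs the loops. Up to a factor independent of $w$, we have $Z_M(w)=\langle T(0)^M\beta\rangle$.

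There are two rows with alternating types. One of them sends every pattern to a multiple of $\beta$, and the other to a multiple of $\beta'$. Hence $T(0)$ is primitive for $w>0$. Let $\Lambda_w$ be its spectral radius and $\psi$ its Perron–Frobenius vector. An alternating row can send $\beta$ to $(nab)^L\beta'$, and $\beta'$ to $(nab)^L\beta$, so
$$\Lambda_w\ge(n\sinh^2(\lambda/2))^L.\tag{2.3}$$

For $w=0$, the matrix $T(0)$ is still irreducible. For any pattern, one of the two alternating rows creates no winding loop. Conversely, suppose a stack of rows produces a pattern and contains winding loops. Take the primal or dual circuit just below the lowest one, and open all edges of the same kind above it. Starting from $\beta$ or $\beta'$ accordingly, we obtain the same pattern without winding loops.

Therefore the limits defining $p_N(w)$ and $\Delta_N(w)$ exist, and
$$\Delta_N(w)=\frac N{2\pi}\log\frac{\Lambda_{\sqrt q}}{\Lambda_w},$$
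where $\Lambda_w$ is continuous in $w\ge0$. For $w>0$, define $\Lambda(z)=\langle T(z)\psi\rangle/\langle\psi\rangle$, so that $\Lambda(0)=\Lambda_w$.

**Lemma 2.2.** *The function $\Lambda(z)$ is a polynomial in $X=ab$. In particular, it is even in $z$. With $p=p_N(w)$, we have*
$$\Lambda(z)=wX^L+Lc^2\Big(\frac wn+p\,\frac{n^2-w^2}{nw}\Big)X^{L-1}+\text{lower powers}.$$

*Proof.* Sum over the two squares above a cap. For the types $(2,1)$, of weight $X$, the horizontal strand passes through and the cap is reproduced above it. The other three choices *open* the cap: they join the two upper strands to the left and right ends of the horizontal strand. Their total weight is $a^2+b^2+nab=c^2$.

If no cap is opened, the horizontal strand forms one extra winding loop. If exactly one cap is opened, that cap is rerouted the other way around the cylinder. The loop through it then changes from contractible to winding, or conversely. The average change of weight is $(1-p)w/n+pn/w$, and it is the same for each of the $L$ caps. ∎

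### 2.3 Bethe ansatz

Let $w=2\cos\varphi$ with $\varphi\in(0,\pi/2)$. Orient the arcs. Give weight $e^{\pm\lambda/4}$ to each left or right quarter turn, and weight $e^{\pm i\varphi}$ to each crossing of a fixed vertical line. This defines a linear map $J$ such that $JT(z)=t(z)J$, and $\langle\cdot\rangle$ factors through $J$ [BKW76]. Here $t(z)$ is the six-vertex transfer matrix with weights $a,b,c$ and twist $e^{\pm i\varphi}$, acting on states with $L$ up arrows.

Set $H=1/\theta=\pi/(2\lambda)$. Convolutions are taken on the circle $\mathbb R/2H\mathbb Z$. Let $P_y$ be the periodization of the Poisson kernel $y/(\pi(x^2+y^2))$, and set $\Theta_y(x)=\pi\int_0^xP_y$. Then
$$\arg\sin\lambda(x+iy)=\frac\pi2-\Theta_y(x),\qquad \tan\Theta_y(x)=\coth(\lambda y)\tan\lambda x.$$
For real $x_1<\dots<x_L<x_1+2H$, define
$$\sigma(z)=\sin^N\lambda z,\qquad Q(z)=\prod_k\sin\lambda(z-x_k),$$
$$\zeta(x)=N\Theta_{1/2}(x)-\sum_k\Theta_1(x-x_k)-\varphi+\frac{\pi(L+1)}2.$$
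The Bethe equations and their Jacobian are
$$\zeta(x_j)=\pi j\quad(1\le j\le L),\qquad\quad \big(\delta_{jk}\,\zeta'(x_j)+\pi P_1(x_j-x_k)\big)_{j,k}.\tag{2.4}$$

We use the following form of the algebraic Bethe ansatz [KBI93, Chapters VII and X]. *If the Bethe equations hold and the Jacobian is invertible, then $t(z)$ has an eigenvector independent of $z$, with eigenvalue*
$$\Lambda_B(z)=\frac{e^{i\varphi}\sigma(z+\frac i2)Q(z-i)+e^{-i\varphi}\sigma(z-\frac i2)Q(z+i)}{Q(z)}=e^{i\varphi}\sigma(z+\tfrac i2)\frac{Q(z-i)}{Q(z)}\big(1-e^{2i\zeta(z)}\big).\tag{2.5}$$
The vector is nonzero by the Gaudin–Korepin norm formula.

## 3 Bethe Roots for $q>4$

### 3.1 From $q=\infty$ to $q>4$

In this subsection, $\lambda>0$ is arbitrary. Set $\tilde x_k=-x_{L+1-k}$ and $\tilde Q(z)=(-1)^LQ(-z)$. We call a solution of (2.4) *good* if
$$\tilde x_1<x_1<\tilde x_2<\dots<\tilde x_L<x_L<\tilde x_1+2H,\tag{3.1}$$
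$$e^{i\varphi}Q(z-\tfrac i2)\tilde Q(z+\tfrac i2)-e^{-i\varphi}Q(z+\tfrac i2)\tilde Q(z-\tfrac i2)=2i\sin\varphi\;\sigma(z).\tag{3.2}$$
Note that (3.1) forces $|x_k|<H$. We extend the roots by $x_{j+L}=x_j+2H$, so that $\zeta(x_j)=\pi j$ for all $j\in\mathbb Z$.

**Lemma 3.1.** *For a good solution, $\zeta$ maps $(x_j,x_{j+1})$ into $(\pi j,\pi(j+1))$, and $\zeta'(x_j)>0$. The Jacobian in (2.4) is positive definite. Moreover, $\Lambda_B$ has no zero in $|\mathrm{Im}\,z|\le1/2$.*

*Proof.* Let $G=Q/\tilde Q$. For $y>0$, a continuous argument of $G(x+iy)$ is
$$A(x+iy)=\pi\sum_k\int_{\tilde x_k}^{x_k}P_y(x-u)\,du.$$
By (3.1), it lies in $(0,\pi)$. For real $z=x$, (3.2) gives $\sin(\varphi-A(x+\frac i2))\ge0$, hence $A(x+\frac i2)\le\varphi$. By the semigroup property of $P_y$,
$$0<A(z)\le\varphi\qquad\text{for }\mathrm{Im}\,z\ge1/2.\tag{3.3}$$

Evaluate (3.2) at $x+\frac i2$ and multiply by $e^{i\varphi}/Q(x+i)$:
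$$Q(x)\frac{e^{2i\varphi}}{G(x+i)}-\tilde Q(x)=2i\sin\varphi\;e^{i\varphi}\,\frac{\sigma(x+\frac i2)}{Q(x+i)}.$$
The right side is nonzero and has argument $\pi(L+1)-\zeta(x)$. By (3.3), the argument of $e^{2i\varphi}/G(x+i)$ lies in $(0,\pi)$. Taking imaginary parts, we see that $\sin\zeta$ equals $Q$ times a smooth nonvanishing function. Its zeros are therefore exactly the $x_j$, and they are simple. This proves the claims on $\zeta$. Since $P_1$ has positive Fourier coefficients, the Jacobian is positive definite.

Substituting (3.2) at $z\pm\frac i2$ into (2.5) gives
$$2i\sin\varphi\;\Lambda_B(z)=e^{2i\varphi}Q(z-i)\tilde Q(z+i)-e^{-2i\varphi}Q(z+i)\tilde Q(z-i).$$
A zero would require $G(z+i)/G(z-i)=e^{4i\varphi}$. For $|\mathrm{Im}\,z|\le1/2$, this ratio has argument $A(z+i)+A(\bar z+i)\in(0,2\varphi]$. Since $2\varphi<4\varphi<2\pi$, there is no zero. ∎

**Proposition 3.2.** *For every $\lambda>0$, there is a good solution with $\Lambda_B=\Lambda$.*

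*Proof.* In the variables $t_j=\lambda x_j$, the Bethe equations are analytic in $e^{-\lambda}$, including at $e^{-\lambda}=0$. There they are linear and nondegenerate, with solution
$$t_j=\frac1L\Big(\pi j-\frac{\pi(L+1)}2+\frac\varphi2\Big).$$
This gives an analytic branch of solutions for large $\lambda$, and it satisfies (3.1).

We first identify the eigenvalue for large $\lambda$. As $\lambda\to\infty$, the matrix $t(0)/c^N$ converges to a matrix that exchanges the two alternating states, with factors $e^{\pm i\varphi}$, and kills all other states. Thus $t(0)$ has exactly one eigenvalue with real part at least $c^N/2$, and it is simple.

Since $\langle\psi\rangle>0$, the vector $J\psi$ is nonzero. By (2.3), it belongs to this eigenvalue. On the other hand, $\prod_k(1-e^{2it_k})\to1+(-1)^Le^{i\varphi}$, and (2.5) gives
$$\frac{\Lambda_B(0)}{c^N}\longrightarrow2\,\mathrm{Re}\,\frac{(-1)^Le^{i\varphi}}{1+(-1)^Le^{i\varphi}}=1.$$
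Hence $J\psi$ is proportional to the Bethe vector, and $\Lambda=\Lambda_B$ for large $\lambda$.

By Lemma 2.2, $\Lambda_B$ is then even. So $\tilde Q$ satisfies the first formula in (2.5), with $\varphi$ replaced by $-\varphi$. Let $W(z)$ be the left side of (3.2). Eliminating $\Lambda_B$ between the two formulas gives
$$\sigma(z+\tfrac i2)W(z-\tfrac i2)=\sigma(z-\tfrac i2)W(z+\tfrac i2).$$
Thus $W/\sigma$ has period $i$. It tends to $2i\sin\varphi$ as $\mathrm{Im}\,z\to\infty$, so (3.2) holds.

Let $(\lambda_0,\infty)$ be the maximal interval on which the branch continues analytically and satisfies (3.1). The vector $\psi$ can be chosen analytic in $\lambda$. Therefore both (3.2) and $\Lambda=\Lambda_B$ hold on this whole interval.

Suppose $\lambda_0>0$, and take a subsequential limit of the roots as $\lambda\downarrow\lambda_0$. It satisfies (2.4), (3.2), and (3.1) with weak inequalities. An equality would give a common real zero $x$ of $Q$ and $\tilde Q$. Then (3.2) at $x+\frac i2$ would give $\sigma(x+\frac i2)=0$, which is false. Hence the limit is good, and its Jacobian is invertible by Lemma 3.1. The implicit function theorem continues the branch past $\lambda_0$, a contradiction. ∎

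### 3.2 Estimate on the counting function

From now on, $q\in(4,5]$ and $R_0\le N\le\ell/R_0$, and we use the roots of Proposition 3.2. Set
$$h=\frac{\log N}\pi,\qquad h'=H-h,\qquad m=\min(h,h').$$
Then $m$ is large, $2\lambda h=\theta\log N$, $s(N)\asymp m$, and $\lambda m\lesssim1$. We split the circle into $I=[-h,h]$ and $I'=[h,2H-h]$. For $x\in I'$, let $d(x)$ be its distance to $I$.

Let $K$ and $\rho$ be the periodic kernels with Fourier multipliers $1/(1+e^{|k|})$ and $1/(2\cosh\frac k2)$. As convolution operators,
$$(1+P_1)(1-K)=1,\qquad(1-K)P_1=K,\qquad(1-K)P_{1/2}=\rho.$$
Both kernels are even and have mass $1/2$. The kernel $\rho$ is the periodization of $\rho_0(x)=1/(2\cosh\pi x)$, so $\rho(x)\asymp e^{-\pi|x|}$ on $[-H,H]$.

The kernel $K$ is the periodization of
$$\frac1\pi\int_0^\infty\frac{\cos kx}{1+e^k}\,dk=\frac1{4\pi x^2}+O(x^{-4}),$$
where the expansion follows by integration by parts. In the same way, for $|x|\le H$ and $j\le3$,
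$$|K^{(j)}(x)|+|P_1^{(j)}(x)|\lesssim(1+|x|)^{-2-j},\tag{3.4}$$
and $\int_{-H}^H|K'(x+iy)|\,dx\lesssim1$ for $|y|\le1/4$.

Let $\mathcal N(x)=j$ on $[x_j,x_{j+1})$, and define the periodic functions
$$E=\frac\zeta\pi-\mathcal N-\frac12,\qquad F=E-K*E.$$
By Lemma 3.1, $E$ is the fractional part of $\zeta/\pi$ minus $1/2$. In particular, $|E|\le1/2$ and $|F|\lesssim1$. We also have $E=F+P_1*F$.

Substituting $\mathcal N'=\zeta'/\pi-E'$ into $\zeta'/\pi=NP_{1/2}-P_1*\mathcal N'$ gives
$$\frac{\zeta'}\pi=N\rho+K'*E,\qquad F'=N\rho-\mathcal N'.\tag{3.5}$$
Put $\bar x=\sum_kx_k/(2H)$. The averages over $[-H,H]$ of $\mathcal N$, $E$ and $F$ are $L/2-\bar x$, $2\bar x-\varphi/\pi$ and $\bar x-\varphi/2\pi$. This fixes the constant of integration:
$$F(x)=N\int_0^x\rho-\mathcal N(x)+\frac L2-\frac\varphi{2\pi}.\tag{3.6}$$

**Proposition 3.3.** *We have the following estimates.*

*(i) For $g\in C^1[0,h]$,*
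$$\Big|\int_0^hg(x)E(\pm x)\,dx\Big|\lesssim\int_0^h(|g|+|g'|)\,e^{-\pi(h-x)}\,dx.$$
*The same bound holds with $E^2-\frac1{12}$ in place of $E$.*

*(ii) On $I'$, we have $|E+\varphi/\pi|\lesssim\min\{(1+d)^{-1},h(1+d)^{-2}\}$. In particular, $\int_{I'}|E+\varphi/\pi|\lesssim\log m$.*

*(iii) We have $F(H)=-\varphi/2\pi+O(e^{-\pi h'})$, and $|E'(x)|\lesssim h'^{-2}$ for $|x-H|\le h'/2$.*

*Proof.* (i) By (3.5), for $|x|\le h-C$ we have $\zeta'\asymp e^{\pi(h-|x|)}$ and $|\zeta''|\lesssim\zeta'$. Both $E$ and $E^2-\frac1{12}$ are bounded, periodic, mean-zero functions of $\zeta$. Integration by parts shows that their integrals from $0$ to $x$ are $O(e^{-\pi(h-|x|)})$. This bound is also true for $h-C\le|x|\le h$, since the integrands are bounded. One more integration by parts gives (i).

(ii) Since $N\int_0^H\rho=L/2$, (3.6) gives
$$F=L-\mathcal N-\frac\varphi{2\pi}+O(e^{-\pi d})\qquad\text{on }I'.$$
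As $F$ is bounded, $I'$ splits into boundedly many intervals on which $\mathcal N$ is constant. At the midpoint of such an interval of length $r\ge 1$, the identity $E=F+P_1*F$ gives
$$E=2(L-\mathcal N)-\frac\varphi\pi+O(1/r).$$
Since $|E|\le1/2$ and $\varphi/\pi<1/2$, either $\mathcal N=L$ or $r\lesssim1$. By monotonicity, $\mathcal N=L$ wherever $d\ge C$.

Thus $F_1=F+\varphi/2\pi$ is $O(1)$ on $I$ and $O(e^{-\pi d})$ on $I'$. Now (ii) follows from $E+\varphi/\pi=F_1+P_1*F_1$ and (3.4).

(iii) The first claim was just proved. For $|x-H|\le h'/2$, we have $E'=N\rho+P_1'*F_1$, which is $O(h'^{-2})$ by (3.4). ∎

## 4 Boundary Arm Exponents for $q>4$

### 4.1 Proof of Theorem 1.2

**Proposition 4.1.** *For every $\lambda>0$ and $\varphi\in(0,\pi/2)$, the roots of Proposition 3.2 satisfy*
$$L\,p_N(2\cos\varphi)\,\sinh\lambda\,\tan\varphi=\sum_{k=1}^L\sin2\lambda x_k.$$

*Proof.* Let $y=e^{2i\lambda z}\to0$ and $S=\sum_ke^{-2i\lambda x_k}$. Expanding (2.5) gives
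$$(-4y)^L\Lambda(z)=2\cos\varphi-y\big[2N\cosh(\lambda-i\varphi)+4S\sinh\lambda\,\sinh(\lambda+i\varphi)\big]+O(y^2).$$
On the other hand, $-4yX=1-2y\cosh\lambda+y^2$. Write $p=p_N(2\cos\varphi)$ and
$$D=\cosh^2\lambda-\cos^2\varphi=|\sinh(\lambda+i\varphi)|^2.$$
Comparing the coefficient of $y$ with the one given by Lemma 2.2, we find
$$S\sinh(\lambda+i\varphi)=L\Big(\frac{\cos^2\varphi+pD}{\cosh\lambda\cos\varphi}\,\sinh\lambda+i\sin\varphi\Big).$$
Multiply by $\sinh(\lambda-i\varphi)/D$ and take imaginary parts. This gives $\mathrm{Im}\,S=-Lp\sinh\lambda\tan\varphi$. ∎

*Proof of Theorem 1.2.* By (3.5), the measure $\sum_k\delta_{x_k}$ equals $N\rho-F'$ on the circle. Since $\rho$ is even and $F=(1-K)E$,
$$\sum_k\sin2\lambda x_k=2\lambda\int F(x)\cos2\lambda x\,dx=\frac{2\lambda}{1+e^{-2\lambda}}\int E(x)\cos2\lambda x\,dx.$$
By Proposition 3.3(i), the part of the last integral over $I$ is $O(1)$. By Proposition 3.3(ii), the part over $I'$ is
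$$-\frac\varphi\pi\int_{I'}\cos2\lambda x\,dx+O(\log m)=\frac\varphi\pi\,\frac{\sin2\lambda h}\lambda+O(\log m)=\frac{2\varphi}{\pi^2}s(N)+O(\log m).$$
Finally, $2\lambda/((1+e^{-2\lambda})\sinh\lambda)=1+O(\lambda)$ and $\lambda s(N)\lesssim1$. Proposition 4.1 now gives the result. ∎

### 4.2 From the cylinder to the half-plane

We take $w=1$, that is, $\varphi=\pi/3$, and write $\mu=\mu^1_{N,M}$.

**Lemma 4.2.** *The measure $\mu$ satisfies the FKG inequality. Let $B$ be a box that does not wrap around the cylinder. Given the edges outside $B$, the law in $B$ lies stochastically between $\mathbb P^0_B$ and $\mathbb P^1_B$.*

*Proof.* Opening an edge $e$ multiplies the weight by $\sqrt q$ or by $1/\sqrt q$. The factor is $\sqrt q$ exactly when $e$ closes a contractible open circuit, or when the clusters of both its endpoints already wind. This is an increasing condition, so the FKG lattice condition holds.

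For $e$ in $B$, the condition holds if the endpoints are connected in $B$. It fails unless they are connected in $B$ or both are connected to $\partial B$. Holley's criterion gives the comparison. ∎

Set $f(R)=s(R)/R$ and $u(R)=\mathbb P^1_{B_R}[0\leftrightarrow\partial B_R]$. The function $u$ is non-increasing. For $2\le R\le\ell/2$, we have $s(R)\asymp\min\{\log R,\log(\ell/R)\}$. Thus $f$ changes by a bounded factor when $R$ does. Increasing $R_0$ if necessary, Theorem 1.2 gives
$$p_N(1)\asymp f(N).\tag{4.1}$$
Below, $c_0$ is small, and bounded values of $R$ are covered by finite energy.

*Proof of (1.1), Lower Bound.* On the cylinder with $N=4R$, a winding cluster of $0$ must reach $\partial B_R$. By Lemma 4.2 and (4.1), we get $u(R)\ge p_{4R}(1)\gtrsim f(R)$. By (2.2),
$$\mathbb P^0_{B_{2R}}[0\leftrightarrow\partial B_R]\gtrsim\mathbb P^1_{B_{2R}}[0\leftrightarrow\partial B_R]\ge u(2R)\gtrsim f(R).$$
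Other boundary conditions only increase the probability. ∎

*Proof of (1.1), Upper Bound.* It suffices to show $u\lesssim f$. Fix a small $\delta>0$ and take $R\ge100/\delta$. Let $V_R$ be the event that $0$ is connected inside $B_{2R}$ to a vertex of height at least $\delta R$.

Suppose $0\leftrightarrow\partial B_{2R}$ but $V_R$ fails. Then $0\leftrightarrow\partial B_R$, and an open path below height $\delta R$ runs from $|x|=R$ to $|x|=2R$. This path crosses of order $1/\delta$ disjoint half-annuli lying outside $B_R$. Given all other edges, each of them is blocked with probability $\gtrsim1$. Together with (2.2), this gives
$$u(4R)\le C\,\mathbb P^0_{B_{4R}}[V_R]+\epsilon_\delta\,u(R),\qquad\text{where }\epsilon_\delta\to0\text{ as }\delta\to0.\tag{4.2}$$

Now take the cylinder with $N=10R$. By Lemmas 2.1 and 4.2, with $\mu$-probability at least $c_\delta$ there is an open winding circuit between heights $\delta R/3$ and $2\delta R/3$. If $V_R$ also occurs, then the cluster of $0$ winds. By FKG and Lemma 4.2,
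$$c_\delta\,\mathbb P^0_{B_{4R}}[V_R]\le p_{10R}(1)\lesssim f(R).$$
Choose $\delta$ so that $\epsilon_\delta f(R)\le f(4R)/2$ for all $R$ in our range. Then
$$\frac{u(4R)}{f(4R)}\le C_\delta+\frac12\,\frac{u(R)}{f(R)}.$$
Iterating along powers of $4$ and using monotonicity gives $u\lesssim f$. ∎

*Proof of (1.2).* The event requires an arm in each of two disjoint translates of $B_{R-1}$. Its probability is therefore at most $u(R-1)^2\lesssim f(R)^2$.

We now know that $u\asymp f$. Taking $\delta$ small in (4.2) gives $\mathbb P^0_{B_{4R}}[V_R]\gtrsim f(R)$. Consider $V_R$, its translate by $(2R,0)$, and a horizontal open crossing of $[-2R,4R]\times[\delta R/3,2\delta R/3]$. Together, they connect $0$ to $(2R,0)$. The FKG inequality and Lemma 2.1 give the lower bound. ∎

## 5 Bulk Exponents for $q>4$

Throughout this section, $\eta=m^{-2}\log m$ and $\varepsilon=E(H)$.

### 5.1 Estimate on the eigenvalue

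**Lemma 5.1.** *For $\varphi\in(0,\pi/2)$, we have*
$$\log\Lambda_{2\cos\varphi}=Ne_\lambda+2\int_{-H}^H\rho'E+O(N^{-3/2}),$$
*where $e_\lambda$ depends only on $\lambda$.*

*Proof.* By Lemma 3.1 and (2.5), the function $1-e^{2i\zeta(z)}$ has no zeros or poles in $0<\mathrm{Im}\,z\le1/2$. Since $\zeta'(x_j)>0$, it has a logarithm $\Psi$ there whose imaginary part on the real axis is $\pi E$. In particular, $\Psi$ is periodic. Its only singularities on the real axis are logarithmic ones at the roots.

The function $\log|\Lambda|$ is harmonic in $|\mathrm{Im}\,z|\le1/2$. Seen from $0$, each side of this strip has harmonic density $\rho_0$. On the upper side, (2.5) gives
$$\log|\Lambda(x+\tfrac i2)|=\log|\sigma(x+i)|+\mathrm{Re}\,\Psi(x+\tfrac i2).$$
The first term produces $Ne_\lambda$.

Let $\Gamma$ be the real axis with the segment $[-h/2,h/2]$ lifted to height $1/4$ and joined to the rest by vertical sides. Note that $2\rho_0(z-\frac i2)=i/\sinh\pi z$. By Cauchy's theorem,
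$$\log\Lambda(0)-Ne_\lambda=\mathrm{Re}\int_\Gamma\frac{i\,\Psi(z)}{\sinh\pi z}\,dz,\qquad 2\int_{\mathbb R}\rho_0'E=\mathrm{Re}\int_\Gamma\frac{i\sinh\pi z}{\cosh^2\pi z}\,\Psi(z)\,dz.$$
The two kernels differ by $i/(\sinh\pi z\cosh^2\pi z)$, which is $O(e^{-3\pi|\mathrm{Re}\,z|})$ on $\Gamma$.

On the real part of $\Gamma$, only $\mathrm{Im}\,\Psi=\pi E$ contributes. This gives $O(e^{-3\pi h/2})=O(N^{-3/2})$. In the lifted rectangle, (3.5) gives $\mathrm{Re}\,\zeta'\gtrsim\sqrt N$, hence $\mathrm{Im}\,\zeta(x+iy)\gtrsim y\sqrt N$. So $\Psi$ is exponentially small in $\sqrt N$ on the top side, and has bounded integral on the vertical sides. These parts also contribute $O(N^{-3/2})$. Finally, $\int_{\mathbb R}\rho_0'E=\int_{-H}^H\rho'E$. ∎

**Lemma 5.2.** *Suppose $g\in C^1[0,H]$ satisfies $|g(x)|+|g'(x)|\lesssim m^{-2}+(1+H-x)^{-2}$. Then*
$$\int_0^Hg(x)E(\pm x)\,dx=\varepsilon\int_h^Hg+O(\eta).$$

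*Proof.* The interval $[0,h]$ contributes $O(m^{-2})$ by Proposition 3.3(i). By Proposition 3.3(ii), we have $\int_h^H|E(\pm x)-\varepsilon|\,dx\lesssim\log m$. This handles the term $m^{-2}$, and all points with $H-x\ge h'/2$. At the remaining points, $|E(\pm x)-\varepsilon|\lesssim(H-x)h'^{-2}$ by Proposition 3.3(iii). They contribute $O(h'^{-2}\log h')=O(\eta)$. ∎

**Proposition 5.3.** *For $\varphi\in(0,\pi/2)$, we have*
$$\frac N\pi\int_{-H}^H\rho'E=\frac1{12}-\frac{\varphi^2}{2\pi^2}\Big(1+\frac\theta2\cot(\theta\log N)\Big)+O(\eta).$$

*Proof.* On $[-H,H]$, we have $\rho'=-\pi\rho\tanh\pi x+O(e^{-\pi(2H-|x|)})$. The function $E^2$ is continuous, and (3.5) gives
$$N\rho E=\tfrac12\big(E^2-\tfrac1{12}\big)'-E\,(K'*E).$$
Multiply by $-\tanh\pi x$ and integrate the first term by parts. By Proposition 3.3(i), the integral of $E^2-\frac1{12}$ against $\cosh^{-2}\pi x$ is $O(e^{-\pi h})$. For the same reason, we may replace $\tanh\pi x$ by $\mathrm{sgn}\,x$ in the second term. Since $K'$ is odd, pairs of points with the same sign cancel. We obtain
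$$\frac N\pi\int_{-H}^H\rho'E=\frac1{12}-\varepsilon^2+2\int_0^H\!\!\int_0^HK'(x+y)E(x)E(-y)\,dx\,dy+O(e^{-\pi m}).\tag{5.1}$$

We apply Lemma 5.2 three times. First, take $g(y)=\int_0^HK'(x+y)E(x)\,dx$. It satisfies the hypothesis: use (3.4) for $x\ge h$, and Proposition 3.3(i) for $x\le h$. This replaces $E(-y)$ by $\varepsilon\mathbf 1_{[h,H]}(y)$ in the double integral.

Second, take $g(x)=\int_h^HK'(x+y)\,dy=K(H-x)-K(x+h)$. With $\tau(v)=\int_v^HK$, the double integral equals
$$\varepsilon^2\int_h^H\big(K(H-x)-K(x+h)\big)dx+O(\eta)=\varepsilon^2\Big(\frac14-2\tau(h')-\tau(2h)\Big)+O(\eta).$$

Third, take $g(x)=K(H-x)$ in the identity $\varepsilon=F(H)+(K*E)(H)$. By Proposition 3.3(iii),
$$\varepsilon=-\frac\varphi{2\pi}+2\varepsilon\Big(\frac14-\tau(h')\Big)+O(\eta),\qquad\text{so}\qquad\varepsilon\big(1+4\tau(h')\big)=-\frac\varphi\pi+O(\eta).$$

Both $\tau(h')$ and $\tau(2h)$ are $O(1/m)$. Therefore (5.1) equals
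$$\frac1{12}-\frac{\varepsilon^2}2\big(1+8\tau(h')+4\tau(2h)\big)+O(\eta)=\frac1{12}-\frac{\varphi^2}{2\pi^2}\big(1+4\tau(2h)\big)+O(\eta).$$
The periodization of $1/(4\pi x^2)$ is $\lambda^2/(4\pi\sin^2\lambda x)$. Hence
$$4\tau(2h)=\frac\lambda\pi\cot2\lambda h+O(m^{-3})=\frac\theta2\cot(\theta\log N)+O(m^{-3}).\qquad∎$$

### 5.2 Proof of Theorem 1.3

Lemma 5.1 and Proposition 5.3 are uniform in $\varphi$, and $\Lambda_w$ is continuous in $w$. Thus, for all $\varphi\in[0,\pi/2]$,
$$\frac N{2\pi}\log\frac{\Lambda_2}{\Lambda_{2\cos\varphi}}=\frac{\varphi^2}{2\pi^2}\Big(1+\frac\theta2\cot(\theta\log N)\Big)+O(\eta).\tag{5.2}$$
It remains to compare $\Lambda_2$ with $\Lambda_{\sqrt q}$.

Cover a long cylinder by $O(M/N)$ boxes of side $N/20$. Each winding cluster meets one of them and crosses an annulus of comparable size around it. Under the random-cluster measure, the number of clusters crossing such an annulus has a geometric tail. To see this, explore them one at a time: by Lemma 2.1, each time there is a probability $\gtrsim1$ that no further one exists. Hence $\mathbb E[k_\circ]\lesssim M/N$. By Jensen's inequality,
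$$1\ge\frac{Z_M(2)}{Z_M(\sqrt q)}=\mathbb E\big[(\cosh\lambda)^{-2k_\circ}\big]\ge\exp(-C\lambda^2M/N).$$
Therefore $0\le N\log(\Lambda_{\sqrt q}/\Lambda_2)\lesssim\lambda^2\lesssim m^{-2}$. Combining this with (5.2) and $m\asymp s(N)$ proves the theorem. ∎
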